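# The superheating field of extreme type-II superconductors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the applied field at which the Meissner state of the Ginzburg–Landau model ceases to be stable as $\varepsilon=1/\kappa\to0$. For a homogeneous sample in any smooth, bounded, simply connected planar domain, this field is $(H_*+o(1))/\varepsilon$, where $H_*$ is the field at which a limiting potential flow becomes sonic. Below it there is exactly one stable vortexless solution, and above it there is none. For Hölder continuous pinning we prove the corresponding criterion in two and three dimensions. For measurable pinning with values in $[b,1]$, we show that the optimal range in the plane is given by the exponent $\frac4\pi\arctan\sqrt b$.

## 1. Introduction

### 1.1 The problem

Let $\Omega\subset\mathbb R^N$, $N\in\{2,3\}$, be smooth, bounded and simply connected. Let $a$ be measurable with $b\le a\le1$, where $0<b<1$. The Ginzburg–Landau energy with pinning is

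$$GL_\varepsilon(u,\mathbf A)=\frac12\int_\Omega|(\nabla-i\mathbf A)u|^2+\frac{(a-|u|^2)^2}{2\varepsilon^2}+\frac12\int|\operatorname{curl}(\mathbf A-h_{\rm ex}A^e)|^2 .$$

Here $h_{\rm ex}\ge0$ and $A^e$ is smooth. If $N=2$, the last integral is over $\Omega$ and $\operatorname{curl}A^e=1$. If $N=3$, it is over $\mathbb R^3$ and $\operatorname{curl}A^e\not\equiv0$ in $\Omega$. Let $\rho_\varepsilon$ be the positive solution of $-\varepsilon^2\Delta\rho=(a-\rho^2)\rho$ with Neumann conditions. For a homogeneous sample, $a\equiv\rho_\varepsilon\equiv1$.

A *solution* is a critical point of $GL_\varepsilon$. It is *stable* if its second variation is nonnegative, as is the case for local minimizers. Its *core set* is

$$\mathcal N(u)=\{|u|<\rho_\varepsilon/2\},$$

and it is *vortexless* if this set is empty. Uniqueness and strict minimality are always understood modulo gauge.

The vortexless (Meissner) state stops minimizing the energy at a field of order $|\log\varepsilon|$, but it stays stable up to the much larger *superheating field*. There are two natural definitions of this field:

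$$H_{sh}^-=\inf\{h_{\rm ex}:\text{there is no stable vortexless solution}\},$$
$$H_{sh}^+=\sup\{h_{\rm ex}:\text{there is a stable vortexless solution}\}.$$

### 1.2 Previous results

Formal asymptotics predict that stability is lost when the superfluid velocity reaches the depairing value $1/\sqrt3$; see Chapman [C]. The corresponding limit problem was studied in [BBC, PK] for $N=2$ and in [BP] for $N=3$.

For $N=2$ and $a\equiv1$, Bonnet, Chapman and Monneau [BCM] constructed locally minimizing Meissner solutions for $\varepsilon h_{\rm ex}$ below a critical value. They proved uniqueness under a pointwise convexity condition on the solution. Pan [P] studied such solutions for $N=3$.

Variational constructions and uniqueness theorems for $h_{\rm ex}\le\varepsilon^{-\alpha}$, with various $\alpha<1$, are due to Serfaty [Se] and Román [R1]. With pinning, Díaz-Vera and Román [DR] state existence for $N=2$ and $\alpha<1/2$. Román [R2] obtains it for $N=3$ and $\alpha<1/4$ under a small-BMO hypothesis. Both papers obtain uniqueness among solutions of small free energy.

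These results bound the superheating field from below. Results in the other direction concern one-dimensional or symmetric situations, such as the half-line for small $\kappa$ [BH] and a symmetric branch in an annulus with prescribed potential [He]. To my knowledge, no matching upper bound was known in a general domain. The difficulty is that a stable solution need not satisfy the convexity condition and might oscillate at scale $\varepsilon$.

### 1.3 The limit problem

Let $X$ be the space of divergence-free fields in $H^1(\Omega)$ tangent to $\partial\Omega$ if $N=2$, and of divergence-free fields in $\dot H^1(\mathbb R^3)$ if $N=3$. Its norm is $\|B\|_X=\|\operatorname{curl}B\|_{L^2}$. Call $J\in L^2(\Omega)$ *solenoidal* if it is orthogonal to $\nabla H^1(\Omega)$. For such $J$, define $TJ\in X$ by $\langle TJ,B\rangle_X=\int_\Omega J\cdot B$ for all $B\in X$.

A *subsonic flow at field $H$* is a vector field $Q$ such that

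$$Q=\nabla\varphi-A,\quad J=(a-|Q|^2)Q\ \text{ is solenoidal},\quad A=HA^e+TJ,\quad 3|Q|^2\le a. \tag{1.1}$$

There is at most one, denoted $Q_H$. Indeed, two such flows satisfy $\int(J_1-J_2)\cdot(Q_1-Q_2)=-\|T(J_1-J_2)\|_X^2$, and $Q\mapsto(a-|Q|^2)Q$ is strictly monotone on $\{3|Q|^2\le a\}$.

For Hölder continuous $a$, let $\mathcal S$ be the set of $H\ge0$ for which $Q_H$ exists. Let $\mathcal S^\circ$ be the subset for which $Q_H$ is Hölder continuous and $3|Q_H|^2<a$ on $\overline\Omega$.

### 1.4 Results

**Theorem 1 (the superheating field).** *Let $N=2$. Assume either that $a\equiv1$, or that $\Omega$ is a disc and $a$ is radial and Hölder continuous. Then there is $H_*\in(0,\infty)$ with $\mathcal S^\circ=[0,H_*)$ and $\mathcal S=[0,H_*]$, and*

$$\lim_{\varepsilon\to0}\varepsilon H_{sh}^-=\lim_{\varepsilon\to0}\varepsilon H_{sh}^+=H_* .$$

*More precisely, given $\eta>0$ and $L<\infty$, there is $c>0$ such that the following hold for small $\varepsilon$.*

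1. *If $\varepsilon h_{\rm ex}\le H_*-\eta$, there is exactly one stable vortexless solution. It is a strict local minimizer.*
2. *If $\varepsilon h_{\rm ex}\ge H_*+\eta$, every vortexless solution is unstable.*
3. *If $H_*+\eta\le\varepsilon h_{\rm ex}\le L$, every stable solution has $|\mathcal N(u)|\ge c\varepsilon$.*

A vortex core has area of order $\varepsilon^2$, so the bound in (3) is the area of order $1/\varepsilon$ cores. For orientation, the limit problem on a half-plane has the first integral $(\operatorname{curl}A)^2=|Q|^2-|Q|^4/2$. This gives the classical value $\sqrt{5/18}$, about $0.745$ times the thermodynamic critical field.

**Theorem 2 (the depairing criterion).** *Let $N\in\{2,3\}$ and let $a$ be Hölder continuous. Then $\mathcal S$ is bounded, and $\mathcal S^\circ$ is open in $[0,\infty)$ and contains $0$. Let $H=\varepsilon h_{\rm ex}$ range over a compact set $\mathcal K$.*

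1. *If $\mathcal K\subset\mathcal S^\circ$, then for small $\varepsilon$ there is exactly one stable vortexless solution. It is a strict local minimizer, and $|u|^2\to a-|Q_H|^2$ uniformly.*
2. *If $\mathcal K\cap\mathcal S=\emptyset$, there is $c>0$ such that for small $\varepsilon$ every stable solution has $|\mathcal N(u)|\ge c\varepsilon$.*

*Moreover, $H_{sh}^-$ and $H_{sh}^+$ are both of exact order $1/\varepsilon$.*

For merely measurable pinning, which is the setting of [DR], the order can change. Put

$$\gamma(b)=\tfrac4\pi\arctan\sqrt b\in(0,1).$$

**Theorem 3 (rough pinning).** *Let $N=2$.*

1. *Let $\alpha<\gamma(b)$ and $\varepsilon<\varepsilon_0(\Omega,b,\alpha)$. For every measurable $a$ with $b\le a\le1$ and every $h_{\rm ex}\le\varepsilon^{-\alpha}$, there is exactly one stable vortexless solution. It is a strict local minimizer, and $|u|/\rho_\varepsilon\to1$ uniformly in $x$, $a$ and $h_{\rm ex}$.*
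2. *There is a fixed $a:\Omega\to\{b,1\}$ such that every sequence of solutions with $\varepsilon\to0$ and $|u|/\rho_\varepsilon\to1$ uniformly satisfies $h_{\rm ex}=O(\varepsilon^{-\alpha})$ for all $\alpha>\gamma(b)$.*

For $b>3-2\sqrt2$, this improves the exponent $1/2$ in [DR, Theorem 1.3]. For $b<3-2\sqrt2$, it shows that that statement needs an additional hypothesis. The uniform Lipschitz bound used in [DR] treats the London potential as divergence free, whereas it satisfies $\operatorname{div}(\rho_\varepsilon^2A)=0$. A related gap in three dimensions is noted in [R2]. We use no result of [DR].

**What is and is not proved.** Existence in Theorem 1(1) for $a\equiv1$ is essentially due to [BCM]. The main new points are the matching upper bound, uniqueness without a convexity or small-energy assumption, and the optimal ranges with pinning. We do not show that $u$ actually vanishes somewhere in $\mathcal N(u)$. In the generality of Theorem 2, we do not treat the borderline set $\mathcal S\setminus\mathcal S^\circ$ or show that it is a single point.

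The proof has two main ingredients. The first is an algebraic inequality showing that stability forces the current to depend monotonically on the velocity (Section 3). The second is a boundary point lemma at a sonic point, where the limit equation degenerates (Section 5). Standard linear elliptic theory [GT] is used freely.

## 2. Preliminaries

Set $A=\varepsilon\mathbf A$ and $H=\varepsilon h_{\rm ex}$, and fix the gauge by requiring $A-HA^e\in X$. With $j=\operatorname{Im}\big(\bar u(\varepsilon\nabla-iA)u\big)$, the equations are

$$-(\varepsilon\nabla-iA)^2u=(a-|u|^2)u,\qquad \nu\cdot(\varepsilon\nabla-iA)u=0\ \text{ on }\partial\Omega, \tag{2.1}$$

$$A=HA^e+Tj. \tag{2.2}$$

Equation (2.1) implies that $j$ is solenoidal. Where $u\neq0$ we write $u=fe^{i\phi}$ and $Q=\varepsilon\nabla\phi-A$, so that $j=f^2Q$ and

$$-\varepsilon^2\Delta f=(a-|Q|^2-f^2)f,\qquad\partial_\nu f=0. \tag{2.3}$$

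For zero-free $u$, (2.1) is equivalent to (2.3) together with $j$ being solenoidal.

If $N=3$, then $-\Delta TJ=J\mathbf 1_\Omega$. If $N=2$, then $\operatorname{curl}TJ\in H_0^1(\Omega)$ and $-\nabla^\perp\operatorname{curl}TJ=J$. In both cases

$$\|TJ\|_{C^{1/2}(\overline\Omega)}\le C\|TJ\|_{H^2(\Omega)}\le C\|J\|_{L^2}. \tag{2.4}$$

For bounded $w$ with $\inf w>0$, let $\mathsf f[w]$ be the unique positive Neumann solution of $-\varepsilon^2\Delta f=(w-f^2)f$. It lies above every nonnegative subsolution and below every positive supersolution. Hence $b\le\rho_\varepsilon^2\le1$, and $\rho_\varepsilon^2\to a$ uniformly if $a$ is continuous. By Kato's inequality, solutions of (2.1) satisfy $|u|\le\rho_\varepsilon$.

**Lemma 2.1.** *Every solution satisfies $\|A-HA^e\|_{C^{1/2}}\le C$. If $H\le L$, then $\varepsilon|\nabla u|+|j|\le C(L)$. If a vortexless solution exists, or if $H\in\mathcal S$, then $H\le C$.*

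*Proof.* Testing (2.1) with $u$ bounds $j$ in $L^2$, and (2.4) gives the first claim. The second follows from elliptic estimates on balls of radius $\varepsilon$.

For a vortexless solution, $HA^e=\varepsilon\nabla\phi-Q-Tj$, with $Q$ and $Tj$ bounded in $L^2$. Since $A^e$ is at positive $L^2$ distance from the space of gradients, $H$ is bounded. The same argument applies to (1.1). ∎

Let $s,\theta$ be Lipschitz functions supported in $\{x\in\overline\Omega:u\ne0\}$, let $B\in X$, and put $\Theta=\varepsilon\nabla\theta-B$. Differentiate $\varepsilon^2GL_\varepsilon$ twice along $(u(1+ts)e^{it\theta},A+tB)$ and subtract (2.3) tested with $fs^2$. The second variation becomes

$$\int_\Omega f^2\Big(\varepsilon^2|\nabla s|^2+2f^2s^2+4s\,Q\cdot\Theta+|\Theta|^2\Big)+\|B\|_X^2. \tag{2.5}$$

The next lemma is the convexity argument of [BCM]; see also [Se, He].

**Lemma 2.2.** *For given $\varepsilon,a,H$, there is at most one solution with $2|Q|^2<f^2$ on $\overline\Omega$. Such a solution is vortexless and is a strict local minimizer.*

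*Proof.* By (2.3), $\sqrt{3/2}\,f$ is a supersolution of the equation for $\rho_\varepsilon$. Thus

$$\tfrac23\rho_\varepsilon^2\le f^2\le\rho_\varepsilon^2. \tag{2.6}$$

The form (2.5) controls $\|s\|_{H^1}^2+\|\nabla\theta\|_{L^2}^2+\|B\|_X^2$. It is therefore coercive transversally to constant phase rotations, which gives strict local minimality.

In terms of $\varrho=f^2$, twice the energy density, apart from the magnetic term, is

$$\varepsilon^2\frac{|\nabla\varrho|^2}{4\varrho}+\varrho|Q|^2+\frac12(a-\varrho)^2 .$$

The first term is convex. The rest is strictly convex in $(\varrho,Q)$ on the convex set $\{2|Q|^2<\varrho\}$. Along the segment joining two such solutions in the variables $(\varrho,\phi,A)$, the energy is thus convex, with zero derivative at both ends. The two solutions therefore coincide. ∎

## 3. Stability forces subsonic flow

### 3.1 An algebraic inequality

We divide $u$ by a reference state, as in [LM]. We then test stability with nonlinear functions of the quotient, as is done for stable solutions of scalar equations (see, for example, [F]). The key is the following choice of functions. With $\delta=r-1$, put

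$$p(r)=\delta-\tfrac12\delta^2,\qquad q(r)=1-\tfrac12\delta^2,\qquad m(r)=2\delta+\tfrac23\delta^3+\tfrac16\delta^4 .$$

Direct differentiation gives

$$(m/r)'=r^2\big[((p/r)')^2+((q/r)')^2\big]=r^{-2}\big[2+\tfrac12(r^2-1)^2\big]. \tag{3.1}$$

Define

$$\begin{aligned}
c_2&=2r^2+m-p^2-q^2-4pq&&=\tfrac13(3+6\delta+12\delta^2+11\delta^3-4\delta^4),\\
c_1&=r^2-1+m-2pq&&=\tfrac13\delta\,(6+6\delta+5\delta^2-\delta^3),\\
c_0&=(r^2-1)m-2r^2p^2&&=\tfrac16\delta^2(12+17\delta^2+12\delta^3-2\delta^4).
\end{aligned}$$

**Lemma 3.1.** *Let $f_0>0$, $2|Q_0|^2\le f_0^2$ and $\frac12\le r\le2$. Then for all $P\in\mathbb R^N$,*

$$\mathcal D:=c_2|P|^2+2c_1\,Q_0\cdot P+c_0f_0^2\ge0,$$

*with equality only if $r=1$ and $P=0$.*

*Proof.* If $\delta=0$, then $\mathcal D=|P|^2$. Otherwise $c_0>0$, and multiplying out gives

$$9(2c_0c_2-c_1^2)=\delta^4\,\Pi(\delta),\qquad \Pi=99+222\delta+209\delta^2+329\delta^3+39\delta^4-70\delta^5+8\delta^6 .$$

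Clearly $\Pi>0$ on $[0,1]$. On $[-\frac12,0]$ we have

$$\Pi'=(222+418\delta)+\delta^2(987+156\delta-350\delta^2+48\delta^3)>0,$$

and $\Pi(-\frac12)=\frac{31}8$. Hence $2c_0c_2>c_1^2$, and in particular $c_2>0$. Minimizing over $P$ gives $\mathcal D\ge f_0^2\big(c_0-c_1^2/(2c_2)\big)>0$. ∎

### 3.2 An exact rigidity theorem

**Proposition 3.2.** *Let $\varepsilon>0$, let $a$ be measurable, and let $(u,A)$ be a stable vortexless solution. Suppose that (2.1), with the same $A$, has a zero-free solution $u_0=f_0e^{i\phi_0}$ with $2|Q_0|^2\le f_0^2$, where $Q_0=\varepsilon\nabla\phi_0-A$. Then $u/u_0$ is a constant of modulus one.*

*Proof.* Write $u/u_0=re^{i\psi}$, $P=Q-Q_0=\varepsilon\nabla\psi$ and $j_0=f_0^2Q_0$. The bound (2.6) applies to $f_0$, so $\frac12\le r\le2$.

Apply (2.5) with $B=0$ to the two pairs

$$(s,\theta)=\tfrac1r(p\cos\psi,\ q\sin\psi),\qquad(s,\theta)=\tfrac1r(p\sin\psi,\ -q\cos\psi), \tag{3.2}$$

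and add the results. Using (3.1), we obtain $\int S\ge0$, where

$$S=f_0^2\Big[(m/r)'\varepsilon^2|\nabla r|^2+(p^2+q^2+4pq)|P|^2+4pq\,Q_0\cdot P+2r^2p^2f_0^2\Big].$$

For later use we keep track of the residual $e_0=-\varepsilon^2\Delta f_0/f_0+|Q_0|^2+f_0^2-a$, which vanishes here. By (2.3),

$$-\varepsilon^2\operatorname{div}(f_0^2\nabla r)+f_0^2r\big(|P|^2+2Q_0\cdot P+f_0^2(r^2-1)+e_0\big)=0 .$$

Multiplying by $m(r)/r$ and integrating gives $\int(I+f_0^2me_0)=0$, where

$$I=f_0^2\Big[(m/r)'\varepsilon^2|\nabla r|^2+m\big(|P|^2+2Q_0\cdot P+f_0^2(r^2-1)\big)\Big].$$

Also $(j-j_0)\cdot P=f_0^2\big[r^2|P|^2+(r^2-1)Q_0\cdot P\big]$. The definitions of $c_0,c_1,c_2$ now give the pointwise identity

$$f_0^2\,\mathcal D=2(j-j_0)\cdot P+I-S. \tag{3.3}$$

Since $j-j_0$ is solenoidal and $P$ is a gradient, integration yields $\int f_0^2\mathcal D\le0$. By Lemma 3.1, $r\equiv1$ and $P\equiv0$. ∎

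### 3.3 Compactness of stable solutions

**Proposition 3.3.** *Let $a$ be Hölder continuous. Let $(u_\varepsilon,A_\varepsilon)$ be stable solutions with $\varepsilon\to0$, $H_\varepsilon\to H$ and $|\mathcal N(u_\varepsilon)|=o(\varepsilon)$. Then $H\in\mathcal S$, and $A_\varepsilon$ converges to the potential $A$ of (1.1) in $C^\beta(\overline\Omega)$ for all $\beta<\frac12$.*

*Proof.* Since (1.1) has at most one solution, we may pass to subsequences. By Lemma 2.1, $A_\varepsilon\to A$ in $C^\beta$ and $j_\varepsilon\rightharpoonup J$ weak-$*$ in $L^\infty$. The limit $J$ is solenoidal, and $A=HA^e+TJ$.

*Step 1: compensated compactness.* Put

$$w_\varepsilon=\frac{u_\varepsilon}{\max(|u_\varepsilon|,\sqrt b/2)},\qquad G_\varepsilon=\varepsilon\operatorname{Im}(\bar w_\varepsilon\nabla w_\varepsilon),\qquad Q_\varepsilon=G_\varepsilon-A_\varepsilon .$$

Then $Q_\varepsilon$ is bounded, and it agrees with the velocity of $u_\varepsilon$ almost everywhere outside $\mathcal N(u_\varepsilon)$. The components of $\operatorname{curl}G_\varepsilon$ are $2\varepsilon$ times the Jacobian minors of $w_\varepsilon$. These minors vanish almost everywhere on $\{|w_\varepsilon|=1\}$, so

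$$\|\operatorname{curl}G_\varepsilon\|_{L^1}\le C\varepsilon^{-1}|\mathcal N(u_\varepsilon)|\to0 .$$

Hence $Q_\varepsilon\rightharpoonup Q=\nabla\varphi-A$ for some $\varphi$. By Murat's lemma, $\operatorname{curl}Q_\varepsilon$ is precompact in $H^{-1}_{\rm loc}$. The div–curl lemma of Murat and Tartar then gives $j_\varepsilon\cdot Q_\varepsilon\rightharpoonup J\cdot Q$. (See [E] for both lemmas.)

Let $\langle\cdot\rangle_x$ denote integration against the Young measure of $(|u_\varepsilon|,Q_\varepsilon)$, in variables $(f,Z)$. This measure is compactly supported in $\{\frac12\sqrt{a(x)}\le f\le\sqrt{a(x)}\}$, and

$$\langle Z\rangle_x=Q,\qquad\langle f^2Z\rangle_x=J,\qquad\langle f^2|Z|^2\rangle_x=J\cdot Q. \tag{3.4}$$

*Step 2: the mean current is subcritical.* Testing (2.1) with $\eta u_\varepsilon$, for cutoffs $\eta\ge0$, gives $\langle f^2|Z|^2\rangle_x\le\langle f^2(a-f^2)\rangle_x$. Put $M=\langle f^2\rangle_x$. The Cauchy–Schwarz and Jensen inequalities give

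$$|J|^2\le M^2(a-M)\le\tfrac4{27}a^3 .$$

So for almost every $x$ there is a vector $k_x$ with $3|k_x|^2\le a(x)$ and $J(x)=(a(x)-|k_x|^2)k_x$.

*Step 3: localization of (3.3).* Fix constants $f_0>0$ and $\ell\in\mathbb R^N$. Take $u_0=f_0e^{i\ell\cdot x/\varepsilon}$, so that $Q_0=\ell-A_\varepsilon$. Let $\eta\in C_c^\infty(\Omega)$ be supported in $\{f_0<\frac32\sqrt a\}$. For small $\varepsilon$, we have $r\ge\frac13$ on $\operatorname{supp}\eta\setminus\mathcal N(u_\varepsilon)$.

Let $\chi(r)$ be smooth, equal to $0$ for $r\le\frac14$ and to $1$ for $r\ge\frac13$. Repeat the computation of Proposition 3.2, multiplying the pairs (3.2) by $\eta\chi(r)$ and the multiplier $m/r$ by $\eta^2\chi(r)$. These test functions are well defined even if $u_\varepsilon$ has zeros, because they involve $\psi$ only through $e^{i\psi}$.

By Lemma 2.1 all integrands are bounded, and the terms containing $\nabla\eta$ are $O(\varepsilon)$. Therefore

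$$\int_{\Omega\setminus\mathcal N(u_\varepsilon)}\eta^2\Big[f_0^2\mathcal D+f_0^2me_0-2(j_\varepsilon-j_0)\cdot P\Big]\le C\varepsilon+C|\mathcal N(u_\varepsilon)| .$$

Pass to the limit using (3.4), and write $k=\ell-A(x)$. For almost every $x$ with $f_0<\frac32\sqrt{a(x)}$,

$$f_0^2\langle\mathcal D\rangle_x+f_0^2\big(|k|^2+f_0^2-a\big)\langle m\rangle_x\le2(J-f_0^2k)\cdot(Q-k). \tag{3.5}$$

Here $\mathcal D$ and $m$ are evaluated at $r=f/f_0$, $Q_0=k$ and $P=Z-k$. Taking rational $(f_0,\ell)$ and using continuity, we see that for almost every $x$, (3.5) holds simultaneously for all $k$ and all such $f_0$.

Choose $k=k_x$ and $f_0^2=a(x)-|k_x|^2$. Then (3.5) reduces to $\langle\mathcal D\rangle_x\le0$. Lemma 3.1 applies on the support of the Young measure, which must therefore be the Dirac mass at $(f_0,k_x)$. Thus $Q(x)=k_x$, and (1.1) holds. ∎

## 4. Proof of Theorem 2

In this section, fix $H_0\in\mathcal S^\circ$ and let $Q_0,J_0,A_0$ be the corresponding solution of (1.1). Put $f_0=(a-|Q_0|^2)^{1/2}$. Then $2|Q_0|^2<f_0^2$ on $\overline\Omega$, and $Q_0\cdot\nu=0$ on $\partial\Omega$. Fix $\beta\in(0,\frac12)$ smaller than the Hölder exponents of $a$ and $Q_0$.

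A parameter $\iota\in\{0,1\}$ lets us treat a prescribed potential ($\iota=0$) and the full system ($\iota=1$) together.

**Lemma 4.1.** *Let $\varepsilon\in[0,1]$ and $F_1,F_2\in C^\beta(\overline\Omega)$. Consider the system*

$$-\varepsilon^2\Delta g+2f_0^2g+2f_0Q_0\cdot P=F_1,$$
$$K:=f_0^2P+2f_0gQ_0-F_2\ \text{ is solenoidal},\qquad P=\nabla\chi-\iota TK,$$

*with $\partial_\nu g=0$ if $\varepsilon>0$. It has a unique solution $(g,P)$, and*

$$\|(g,P)\|_{C^\beta}\le C\|(F_1,F_2)\|_{C^\beta}$$

*with $C$ independent of $\varepsilon$.*

*Proof.* Apply the Lax–Milgram theorem to the form

$$\int\varepsilon^2|\nabla g|^2+2f_0^2g^2+4f_0g\,Q_0\cdot P+f_0^2|P|^2\ +\ \|B\|_X^2,\qquad P=\nabla\chi-B,\quad B\in\iota X .$$

It gives a unique solution and a uniform $L^2$ bound. By (2.4) we can move $TK$ into the data, so we may assume $\iota=0$.

For each fixed $\varepsilon$, the pair $w=(g,\nabla\chi)$ lies in $C^\beta$. For $\varepsilon>0$ this follows from $g\in H^2$ and Schauder theory for $\chi$. For $\varepsilon=0$, eliminating $g$ leaves an elliptic equation with matrix $f_0^2I-2Q_0\otimes Q_0$.

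We prove uniformity by Simon's scaling method [Si]. Suppose that $\|w_k\|_{C^\beta}=1$ while the data tend to zero in $C^\beta$. By the $L^2$ bound and interpolation, $w_k\to0$ uniformly. So there are points $x_k,x_k'$ with

$$\lambda_k=|x_k-x_k'|\to0,\qquad|w_k(x_k)-w_k(x_k')|\ge c\lambda_k^\beta .$$

Pass to a subsequence. Let $z_k=x_k$ if $\operatorname{dist}(x_k,\partial\Omega)/\lambda_k\to\infty$, and otherwise let $z_k$ be the boundary point nearest to $x_k$. The functions

$$\lambda_k^{-\beta}\big(w_k(z_k+\lambda_ky)-w_k(z_k)\big)$$

converge locally uniformly, on $\mathbb R^N$ or on a half-space, to a nonconstant pair $(g,\nabla\chi)$ of size $O(|y|^\beta)$.

Since $w_k\to0$ uniformly, the oscillation of the coefficients does not contribute to the limit. With $f_0$ and $Q_0$ frozen at $\lim z_k$, we obtain

$$-\mu\Delta g+(1-\mu)(2f_0^2g+2f_0Q_0\cdot\nabla\chi)=\text{const},\qquad f_0^2\Delta\chi+2f_0Q_0\cdot\nabla g=0,$$

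where $\mu=\lim\varepsilon_k^2/(\varepsilon_k^2+\lambda_k^2)\in[0,1]$. The constants in the rescaled first equation stay bounded, as one sees by testing with a fixed bump function.

In the half-space case, $K_k\cdot\nu=0$ and $Q_0\cdot\nu=0$ give $\partial_\nu\chi=0$; the curvature of the boundary contributes only $O(\lambda_k^{1-\beta})$. If $\mu>0$, we also have $\partial_\nu g=0$. Even reflection therefore gives a solution on $\mathbb R^N$.

The determinant of the symbol at frequency $\zeta$ is a nonzero multiple of

$$\mu|\zeta|^4+2(1-\mu)\big(f_0^2|\zeta|^2-2(Q_0\cdot\zeta)^2\big),$$

which is positive for $\zeta\ne0$. So $g$ and $\chi$ are polynomials. The growth bound makes $(g,\nabla\chi)$ constant, a contradiction. ∎

**Lemma 4.2.** *If $\varepsilon\ge0$ and $\|E\|_{C^\beta}$ are small, there are $f,Q,\varphi$ solving (2.3) such that*

$$f^2Q\ \text{ is solenoidal},\qquad Q=\nabla\varphi-A,\qquad A=A_0+E+\iota T(f^2Q-J_0).$$

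*For $\varepsilon=0$ the boundary condition in (2.3) is omitted. Moreover, $(f,Q)\to(f_0,Q_0)$ in $C^\beta$ as $(\varepsilon,E)\to0$.*

*Proof.* The function $f_0$ is a $C^\beta$ limit of smooth functions with zero normal derivative. Letting these converge slowly enough, we obtain $\tilde f\to f_0$ and $\varepsilon^2\Delta\tilde f\to0$ in $C^\beta$ as $\varepsilon\to0$. For $\varepsilon=0$, take $\tilde f=f_0$.

Write $f=\tilde f+g$ and $Q=Q_0-E+P$. The problem becomes the system of Lemma 4.1 with

$$F_1=\varepsilon^2\Delta\tilde f-f(|Q|^2+f^2-a)+2f_0^2g+2f_0Q_0\cdot P,$$
$$F_2=f_0^2P+2f_0gQ_0-(f^2Q-J_0).$$

These are cubic polynomials in $(g,P)$ with coefficients bounded in $C^\beta$. Their constant and linear coefficients tend to zero in $C^\beta$ as $(\varepsilon,E)\to0$. The contraction principle in a small ball of $C^\beta$ gives the result. ∎

**Proof of Theorem 2.** The set $\mathcal S$ is bounded by Lemma 2.1, and clearly $0\in\mathcal S^\circ$. Part (2) follows from Proposition 3.3 by contradiction.

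Apply Lemma 4.2 with $\iota=1$ and $E=(H-H_0)A^e$. The case $\varepsilon=0$ shows that $\mathcal S^\circ$ is open and that $Q_H$ depends continuously on $H\in\mathcal S^\circ$. For small $\varepsilon>0$ and $H$ near $H_0$, we obtain a solution $(fe^{i\varphi/\varepsilon},A)$ with $2|Q|^2<f^2$ and with the stated convergence. By Lemma 2.2 it is vortexless and a strict local minimizer.

For uniqueness, it suffices to consider stable vortexless solutions $(u_\varepsilon,A_\varepsilon)$ with $H_\varepsilon\to H_0\in\mathcal K$. By Proposition 3.3, $E=A_\varepsilon-A_0\to0$ in $C^\beta$. Lemma 4.2 with $\iota=0$ then gives a solution of (2.1) with potential $A_\varepsilon$ and with $2|Q|^2<f^2$. By Proposition 3.2, this solution equals $u_\varepsilon$ up to a constant phase. Lemma 2.2 now identifies $(u_\varepsilon,A_\varepsilon)$ with the solution constructed above.

Finally, $H_{sh}^-\ge c/\varepsilon$ by part (1), and $H_{sh}^+\le C/\varepsilon$ by Lemma 2.1. ∎

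## 5. The sonic threshold: proof of Theorem 1

Let $N=2$. For $H\in\mathcal S$, put $h=\operatorname{curl}A$ and $V=Q_H^\perp$. Then (1.1) gives

$$\operatorname{div}V=h,\qquad\nabla h=(a-|V|^2)V,\qquad h=H\ \text{ on }\partial\Omega. \tag{5.1}$$

Let $H_*=\sup\{H:[0,H]\subset\mathcal S^\circ\}$. By Theorem 2, $0<H_*<\infty$ and $H_*\notin\mathcal S^\circ$. Theorem 1 will follow from Theorem 2 and Lemma 2.1 once we prove

$$H_*=\max\mathcal S. \tag{5.2}$$

The issue is to exclude a flow that stays sonic at some point over a whole interval of fields.

### 5.1 The radial case

By uniqueness, $h$ is radial and $V=v(r)e_r$, with

$$v(r)=\frac1r\int_0^rs\,h(s)\,ds,\qquad h'=(a-v^2)v .$$

The solution is determined by $h(0)$, and $\mathcal S$ is closed by the Arzelà–Ascoli theorem. The function $(a-v^2)v$ increases in the subsonic range. So increasing $h(0)$ strictly increases both $h$ and $v\ge0$ at every $r>0$. Every nonmaximal element of $\mathcal S$ therefore lies in $\mathcal S^\circ$, which proves (5.2).

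### 5.2 General domains

Now let $a\equiv1$. In this subsection we write

$$v=|V|,\qquad j(v)=v-v^3,\qquad v_c=1/\sqrt3,\qquad j_c=j(v_c),\qquad q=v_c-v .$$

Then

$$j_c-j(v)=q^2(\sqrt3-q). \tag{5.3}$$

We have $V=\mathcal A(\nabla h)$, where $\mathcal A$ is odd, continuous and monotone on the closed disc of radius $j_c$. In the open disc, $\mathcal A$ is smooth and $D\mathcal A$ is symmetric with $D\mathcal A\ge I$. The function $\xi=H-h$ solves

$$-\operatorname{div}\mathcal A(\nabla\xi)+\xi=H,\qquad\xi=0\ \text{ on }\partial\Omega .$$

By comparison, $0\le\xi\le H$, and $\xi$ is nondecreasing in $H\in\mathcal S$.

Near $\partial\Omega$, let $t$ be the distance to the boundary, let $s$ be the arclength coordinate of the nearest boundary point, and put $\nu=-\nabla t$. In Steps 1 and 2 we consider $H<H_*$. Then $h$ is smooth on $\overline\Omega$, and the constants below do not depend on $H$.

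**Step 1. The gradients $\nabla h$ are equicontinuous on $\overline\Omega$.**

Put $M=D\mathcal A(\nabla h)$. Since $DV=MD^2h$, we have $\operatorname{tr}((DV)^2)=|M^{1/2}D^2h\,M^{1/2}|^2\ge|D^2h|^2$. Since $V=v\nu$ on the boundary,

$$\int_\Omega h^2-\operatorname{tr}((DV)^2)=2\int_\Omega\det DV=\int_{\partial\Omega}v^2\operatorname{div}\nu .$$

Hence $\|D^2h\|_{L^2}\le C$.

Fix $x\in\overline\Omega$ and a small $\delta>0$, and put $\omega=|\log\delta|^{-1/2}$. By the Courant–Lebesgue lemma, there is $r\in(\delta,\sqrt\delta)$ such that $\nabla h$ oscillates by at most $C\omega$ on $\Gamma=\partial B_r(x)\cap\Omega$. Let $U=B_r(x)\cap\Omega$. We claim that a bound of the same form holds on all of $\partial U$. If $x$ is an interior point, then $\partial U=\Gamma$ for small $\delta$.

Suppose that $x\in\partial\Omega$, and let $\ell=|\nabla\xi|$ at an endpoint of $\Gamma$. The arc $\Gamma$ is nearly a half-circle, so integrating from its endpoints gives $|\xi-\ell t|\le C_1\omega t$ on $\Gamma$. Consider the barriers

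$$w_\pm=(\ell\pm2C_1\omega)t\mp C_2t^2 .$$

Since $D\mathcal A\ge I$, for large $C_2$ and small $\delta$ we have $-\operatorname{div}\mathcal A(\nabla w_-)\le0$ in $U$. If $\ell+2C_1\omega<j_c$, we also have $-\operatorname{div}\mathcal A(\nabla w_+)\ge H_*$. Otherwise we use $|\nabla\xi|\le j_c$ in place of the upper barrier. Comparison gives $\big||\nabla\xi|-\ell\big|\le2C_1\omega$ on $\partial U\cap\partial\Omega$, proving the claim.

Each directional derivative satisfies

$$\operatorname{div}(M\nabla\partial_eh)=\partial_eh. \tag{5.4}$$

Stampacchia's maximum principle uses only the lower bound $M\ge I$. It gives $\operatorname{osc}_U\partial_eh\le C\omega+C|U|$, which proves equicontinuity.

Choose $H_k\uparrow H_*$ such that $h_k\to h_*$ in $C^1(\overline\Omega)$. Then $V_k\to V_*$ uniformly, and so $H_*\in\mathcal S$. By elliptic regularity, the convergence is smooth on compact subsets of $\{x\in\overline\Omega:v_*<v_c\}$. Since $H_*\notin\mathcal S^\circ$, we must have $\max v_*=v_c$.

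**Step 2. The speed is Lipschitz along level curves of $h$ near sonic points.**

We claim that there is $v_2<v_c$ such that, for large $k$,

$$|\partial_\tau v_k|\le C\quad\text{on }\{v_k\ge v_2\}, \tag{5.5}$$

where $\tau$ is the unit tangent to the level curves of $h_k$. Lipschitz bounds at sonic points of nozzle flows were obtained by Wang and Xin [WX]. Here we use a Bernstein argument.

Drop the index $k$ and work where $v\ge v_c/2$. Write $V=vn$, $n=(\cos\theta,\sin\theta)$ and $\tau=n^\perp$. Subscripts $n$ and $\tau$ denote directional derivatives. Put

$$y=v_\tau,\qquad z=v_n,\qquad\varkappa=\theta_\tau,\qquad g(v)=j'(v)/j(v)>0 .$$

The equations $\operatorname{div}(vn)=h$ and $\operatorname{curl}(jn)=0$, and the commutator of the frame, read

$$z=h-v\varkappa,\qquad\theta_n=gy,\qquad[\partial_n,\partial_\tau]=-gy\,\partial_n-\varkappa\,\partial_\tau . \tag{5.6}$$

Also $h_n=j$ and $h_\tau=0$. Applying the commutator to $v$ and to $\theta$ gives

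$$y_n+v\varkappa_\tau=-(gz+2\varkappa)y,\qquad\varkappa_n=gy_\tau+(g'-g^2)y^2-\varkappa^2. \tag{5.7}$$

Let $\mathcal L=\partial_n^2+vg\,\partial_\tau^2$. Since $z_n=j-z\varkappa-v\varkappa_n$,

$$\mathcal Lv=j-z\varkappa+v\varkappa^2-v(g'-g^2)y^2 .$$

Differentiate the first equation of (5.7) along $n$ and the second along $\tau$, and apply the commutator to $\varkappa$. This yields

$$\begin{aligned}-\mathcal Ly={}&v(3g'-2g^2)yy_\tau+v(g'-g^2)'y^3+(z-3v\varkappa)\varkappa_\tau+(gz+2\varkappa)y_n\\&+y\big[g'z^2+gj-gz\varkappa+2(1-vg)\varkappa_n\big].\end{aligned}$$

We have $g=O(q)$, $\varkappa=O(1+|z|)$ and $-vg'=\mu+O(q)$, where $\mu=3\sqrt3$. Eliminating $\varkappa_\tau$ and $\varkappa_n$ by (5.7), we obtain

$$\begin{aligned}\mathcal Lv&=(\mu+O(q))y^2+O(1+z^2),\\ \mathcal Ly&=(3\mu+O(q))\,yy_\tau+O(1+|z|)\,y_n+O(1+y^2+z^2)\,y.\end{aligned} \tag{5.8}$$

Take $v_1<v_c$ close to $v_c$. Put $v_2=(v_1+v_c)/2$ and $\Phi(v)=\frac13\log(v-v_1)$, so that $\Phi''=-3\Phi'^2$. We maximize

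$$Y=\log|y|-\Phi(v)-\Lambda h$$

over $\{v\ge v_2\}$, where $\Lambda$ will be chosen after $v_1$. The last two terms are bounded on this set, so it suffices to bound $|y|$ at the maximum point. We may assume that $|y|\ge1$ there. There are three cases.

*The maximum has $v=v_2$.* The bound follows from the smooth convergence in Step 1.

*The maximum lies on $\partial\Omega$ and has $v>v_2$.* There $n=\nu$, and $\varkappa$ is the curvature of $\partial\Omega$. So $\varkappa$, $\varkappa_\tau$ and $z$ are bounded, and (5.7) gives $|y_n/y|\le C$. Then $Y_n\le C+C\Phi'-\Lambda j<0$ for large $\Lambda$, which is impossible at a boundary maximum.

*The maximum is interior and has $v>v_2$.* There $y_\tau=\Phi'y^2$ and $y_n/y=\Phi'z+\Lambda j$. Using (5.8) and $\mathcal Lh=j'z$, we find

$$0\ge\mathcal LY\ge\big[(2\mu-Cq)\Phi'-C\big]y^2+\big[2\Phi'^2-C\Phi'-C\big]z^2-C'(1+|z|).$$

Here $C$ is independent of $v_1$ and $\Lambda$, and we have discarded the positive term $2\Phi'^2vg\,y^2$. Since $\Phi'\ge1/(3(v_c-v_1))$, both brackets exceed $1$ when $v_1$ is close to $v_c$. Hence $|y|$ is bounded, and (5.5) follows.

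**Step 3. Expansion at a sonic point.**

By (5.4), $v_k$ attains its maximum at some $x_k\in\partial\Omega$. At that point $0\le z=H_k-v_k\varkappa$. Passing to a subsequence, $x_k\to x_0$, where

$$v_*(x_0)=v_c,\qquad F:=H_*-v_c\operatorname{div}\nu(x_0)\ge0 .$$

Put $s=0$ at $x_0$, and let $\vartheta$ be the angle from $\nu$ to $n$. On a fixed neighbourhood of $x_0$, we have $v_k\ge v_2$ and $|\vartheta_k|\le\pi/3$ for large $k$.

By (5.5) and (5.6), $|\partial_n\vartheta_k|\le Cq_k+C|\vartheta_k|$. The integral curve of $n$ from a point at distance $t$ reaches $\partial\Omega$, where $\vartheta_k=0$, within length $2t$. Apply Gronwall's inequality along it and let $k\to\infty$. For the solution at $H_*$, from which we now drop the star, this gives

$$\vartheta=o(t)\quad\text{as }x\to x_0. \tag{5.9}$$

Near $x_0$, the pair $(s,\xi)$ is a coordinate system and $\xi=(j_c+o(1))t$. By (5.5), $q$ is Lipschitz in $s$ at fixed $\xi$.

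Fix $\sigma\in(0,1)$ and let $R_\lambda=\{|s|<\sigma\lambda,\ 0<t<\lambda\}$, with $\lambda\to0$. We claim that

$$q\le Ft+C\sigma\lambda+o(\lambda)\quad\text{on }R_\lambda, \tag{5.10}$$

with $C$ independent of $\sigma$.

Let $x\in R_\lambda$. Apply the divergence theorem to $W=v_c\nu-V$ on $\{|s|<\sigma\lambda,\ 0<\xi<\xi(x)\}$. This region has area $(2+o(1))\sigma\lambda\,t(x)$, and $\operatorname{div}W=-F+o(1)$ in it. The outward fluxes are as follows.

- On $\partial\Omega$, the flux density is $q\le C\sigma\lambda$.
- On the level curve through $x$, it is $-q+o(\lambda)$, by (5.9).
- The two sides contribute $o(\lambda^2)$ in total, again by (5.9).

So the average of $q$ on the level curve is at most $Ft(x)+C\sigma\lambda+o(\lambda)$. Since $q$ is Lipschitz along that curve, (5.10) follows.

Put $\zeta=j_ct-\xi$. By (5.3) and (5.9), $\partial_t\zeta=j_c-j(v)\cos\vartheta\le\sqrt3q^2+o(\lambda^2)$. Hence, on $\overline{R_\lambda}$,

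$$\zeta\le\sqrt3\,\lambda^3\Big(\int_0^1(Ft+C\sigma)^2dt+o(1)\Big). \tag{5.11}$$

**Step 4. No larger field admits a subsonic flow.**

Suppose that $\tilde H\in\mathcal S$ and $\tilde H>H_*$. Let $\tilde V,\tilde\xi$ be the corresponding solution, and put $\tilde\zeta=j_ct-\tilde\xi$. The gradient bound and comparison give $0\le\tilde\zeta\le\zeta$.

Write $\tilde V=(v_c-p)\nu+w\nu^\perp$, so that $p\ge0$. Then

$$\partial_t\tilde\zeta=p^2(\sqrt3-p)+w^2(v_c-p)\ge c\,(p^2+w^2). \tag{5.12}$$

The inequality is clear for small $(p,w)$. Elsewhere it follows by compactness, because $j_c-(1-|\tilde V|^2)\tilde V\cdot\nu$ is positive on $\{|\tilde V|\le v_c\}$ except at $v_c\nu$.

By (5.11) and (5.12), the functions $p_\lambda=\lambda^{-1}p(\lambda s,\lambda t)$ and $w_\lambda=\lambda^{-1}w(\lambda s,\lambda t)$ are bounded in $L^2(R_1)$. Let $\bar p\ge0$ and $\bar w$ be weak limits along a sequence $\lambda\to0$. Since $\lambda p_\lambda\to0$ in measure, lower semicontinuity in (5.12) gives

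$$\int_{R_1}\bar p^2\le2\sigma\int_0^1(Ft+C\sigma)^2dt. \tag{5.13}$$

The tangential component of the second equation in (5.1) reads $(1-|\tilde V|^2)w=\pm(1+O(t))\partial_s\tilde\zeta$. Since $1-|\tilde V|^2=\frac23+O(p+w^2)$, we get

$$\tfrac23w_\lambda=\pm\partial_s\big[\lambda^{-2}\tilde\zeta(\lambda s,\lambda t)\big]+O_{L^1}(\lambda).$$

The bracket tends to zero uniformly by (5.11). Therefore $\bar w=0$.

Next, $\operatorname{div}(p\nu-w\nu^\perp)=-\tilde F+o(1)$ on $R_\lambda$, where $\tilde F=F+\tilde H-H_*$. In the limit this becomes $\partial_t\bar p=\tilde F$. Since $\bar p\ge0$, it follows that $\bar p\ge\tilde Ft$.

Insert this in (5.13), divide by $2\sigma$ and let $\sigma\to0$. We obtain $\tilde F^2\le F^2$, contradicting $\tilde F>F\ge0$. This proves (5.2) and Theorem 1. ∎

## 6. Rough pinning: proof of Theorem 3

We use the following theorem of Piccinini and Spagnolo [PS]. If $\sigma$ is a scalar measurable function with $1\le\sigma\le1/b$, then planar solutions of $\operatorname{div}(\sigma\nabla z)=0$ satisfy interior $C^{\gamma(b)}$ estimates, uniformly in $\sigma$.

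It follows that, for $0<\gamma'<\gamma(b)$,

$$-\operatorname{div}(\sigma\nabla\xi)=G,\quad\xi\in H_0^1(\Omega)\qquad\Longrightarrow\qquad\|\xi\|_{C^{\gamma'}(\overline\Omega)}\le C\|G\|_\infty. \tag{6.1}$$

Indeed, Campanato iteration handles the right-hand side. At the boundary one flattens conformally and reflects oddly, which keeps the coefficient scalar and preserves its range.

**Proof of (1).** Choose $\delta>0$ and $\gamma'>0$ with $3\delta^2<b$ and $\alpha<\gamma'<\gamma(b-\delta^2)$. Given $Q\in C(\overline\Omega)$ with $|Q|\le\delta$, put $f=\mathsf f[a-|Q|^2]$. Comparison and elliptic estimates give

$$\big(1-\|Q\|_\infty^2/b\big)\rho_\varepsilon^2\le f^2\le\rho_\varepsilon^2,\qquad|\nabla f|\le C/\varepsilon. \tag{6.2}$$

Let $\xi\in H_0^1(\Omega)$ solve

$$-\operatorname{div}(f^{-2}\nabla\xi)=H-\xi, \tag{6.3}$$

and put $\hat Q=f^{-2}\nabla^\perp\xi$. We have $0\le\xi\le H$. So (6.1), with $b-\delta^2$ in place of $b$, gives $\|\xi\|_{C^{\gamma'}}\le CH$. Schauder estimates on balls of radius $\varepsilon$ then give

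$$\|\hat Q\|_\infty\le CH\varepsilon^{\gamma'-1}\le C\varepsilon^{\gamma'-\alpha}.$$

For small $\varepsilon$, the map $Q\mapsto\hat Q$ is therefore a continuous compact self-map of $\{\|Q\|_\infty\le\delta\}$, and it has a fixed point.

At the fixed point, $A=HA^e+T(f^2Q)$ satisfies $\operatorname{curl}A=H-\xi=-\operatorname{curl}Q$. Thus $Q+A=\varepsilon\nabla\phi$ for some $\phi$, and $(fe^{i\phi},A)$ is a solution with $\|Q\|_\infty\le C\varepsilon^{\gamma'-\alpha}$. Lemma 2.2 and (6.2) give all the assertions except uniqueness.

Now let $(u,A)$ be any stable vortexless solution. Then $h=\operatorname{curl}A$ solves $\operatorname{div}(|u|^{-2}\nabla h)=h$ with boundary value $H$, so $0\le h\le H$. Repeat the fixed point argument with this fixed function $h$ as the right-hand side of (6.3). It produces a solution of (2.1) with potential $A$ and with $2|Q|^2<f^2$. Proposition 3.2 and Lemma 2.2 give uniqueness. ∎

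**Proof of (2).** Choose conformal coordinates $y$ that identify a neighbourhood in $\Omega$ of a boundary point with the upper half-disc $B_1^+$. Let $a=b$ on $B_1^+\cap\{|y_1|<y_2\}$, and $a=1$ elsewhere.

Write $\gamma=\gamma(b)$, so that $\tan^2(\gamma\pi/4)=b$. Define $\Theta$ on $[0,\pi]$, symmetric about $\pi/2$, by

$$\Theta(\vartheta)=\sin\gamma\vartheta\ \text{ on }[0,\tfrac\pi4],\qquad\Theta(\vartheta)=\sqrt b\,\cos\gamma(\vartheta-\tfrac\pi2)\ \text{ on }[\tfrac\pi4,\tfrac\pi2].$$

Both $\Theta$ and $\Theta'/a$ are continuous. So, with $a$ extended conically, $|y|^\gamma\Theta$ is a positive solution of $\operatorname{div}(a^{-1}\nabla Z)=0$ in the half-plane that vanishes on its boundary. By the boundary Harnack principle [CFMS], every such solution is a multiple of this one.

Consider solutions with $|u|/\rho_\varepsilon\to1$ uniformly and $H>0$. The function $\xi=1-(\operatorname{curl}A)/H$ satisfies

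$$-\operatorname{div}(|u|^{-2}\nabla\xi)+\xi=1,\qquad 0\le\xi\le1,\qquad\xi=0\ \text{ on }\partial\Omega .$$

By uniform ellipticity, $\xi$ is bounded below on compact subsets of $\Omega$, independently of $\varepsilon$. Lemma 2.1 gives $H|\nabla\xi|=|j|\le C$, so

$$H\xi\le Cy_2\quad\text{in }B_1^+. \tag{6.4}$$

Let $z$ solve $\operatorname{div}(|u|^{-2}\nabla z)=0$ in $B_1^+$ with the boundary values of $\xi$. Then $0<z\le\xi$ and $z(e_2/2)\ge c$.

Fix $\alpha>\gamma$. We claim that there is $K$ such that, for small $\varepsilon$,

$$z(re_2/2)\ge2^{-\alpha}z(re_2)\qquad\text{whenever }K\varepsilon\le r\le1/K. \tag{6.5}$$

If not, (6.5) fails along a sequence with $r\to0$ and $r/\varepsilon\to\infty$. The functions $z(ry)/z(re_2)$ are locally bounded on the closed half-plane, by Harnack's inequality and the Carleson estimate [CFMS]. They are equicontinuous by the De Giorgi–Nash theorem.

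Their coefficients converge almost everywhere to $a^{-1}$. Indeed, where $a$ is constant,

$$\varepsilon^2\Delta(\rho_\varepsilon-\sqrt a)=\rho_\varepsilon(\rho_\varepsilon+\sqrt a)(\rho_\varepsilon-\sqrt a),$$

so $\rho_\varepsilon-\sqrt a$ decays exponentially on the scale $\varepsilon$.

A subsequence therefore converges to $|y|^\gamma\Theta/\Theta(\pi/2)$. Its value at $e_2/2$ is $2^{-\gamma}>2^{-\alpha}$, a contradiction. This proves (6.5).

Iterating (6.5) gives $\xi(re_2)\ge c\varepsilon^\alpha$ for some $r\le K\varepsilon$. By (6.4), $H\varepsilon^\alpha\le C\varepsilon$, that is, $h_{\rm ex}\le C\varepsilon^{-\alpha}$. ∎
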